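\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\pt}{\mathsf{p}}
\newcommand{\tV}{\widetilde{V}}
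\newcommand{\Vloc}{\widetilde{V}_{\mathrm{loc}}}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\title[Quantum cohomology of Hilbert schemes of K3 surfaces]{Quantum cohomology of Hilbert schemes of K3 surfaces via the Lie algebra of BPS states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a projective K3 surface. We determine the reduced small quantum cohomology of the Hilbert scheme $S^{[n]}$ for every $n$. We show that quantum multiplication by divisors obeys the formula that Maulik and Okounkov found for Nakajima quiver varieties, with the Lie algebra of the quiver replaced by Borcherds' Lie algebra of physical states for the Mukai lattice. Via the no-ghost theorem, the two-point Gromov--Witten invariants become genus one correlation functions of free bosons. From this we deduce Oberdieck's conjecture, a closed formula for these invariants in terms of the Jacobi theta function. We also give a residue formula for all three-point invariants.
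\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and main results}
The quantum cohomology of a Nakajima quiver variety is controlled by a Lie algebra. Maulik and Okounkov \cite{MO} used stable envelopes to build a Lie algebra $\mathfrak g_Q$ acting on the cohomology of the varieties attached to a quiver $Q$. They showed that, after a change of sign in the K\"ahler variables $s^\alpha$, quantum multiplication by a divisor is
\begin{equation}\label{MOformula}
D\ast{}=D\cup{}-\hbar\sum_{\alpha>0}(D\cdot\alpha)\frac{s^\alpha}{1-s^\alpha}\,e_\alpha e_{-\alpha}+\text{scalar},
\end{equation}
where $e_{\pm\alpha}$ run over dual bases of the root spaces. Botta and Davison \cite{BD} identified $\mathfrak g_Q$ with the BPS Lie algebra of the preprojective algebra (see also \cite{SV}). They also identified the cohomology of a quiver variety with a root space in the BPS Lie algebra of the framed quiver. Read through their theorems, \eqref{MOformula} no longer refers to stable envelopes. It says that rational curves in one moduli space of objects of a 2-Calabi--Yau category are counted by the adjoint action of the cohomology of the others.

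In this form the statement makes sense for compact moduli spaces, which have no torus actions and no stable envelopes. In this paper we prove it for the Hilbert schemes $S^{[n]}$ of a projective K3 surface $S$, and use it to compute their Gromov--Witten invariants.

Fix $n\geq2$. For $\gamma\in H^2(S)$ let $D(\gamma)$ be the induced class on $S^{[n]}$. We write $d=\beta+mA$ for the class in $H_2(S^{[n]},\Z)$ with $\int_dD(\gamma)=\beta\cdot\gamma$ and $\int_dc_1(\cO^{[n]})=m$. Throughout, $\beta\in\mathrm{Pic}(S)$ has positive degree with respect to a fixed polarisation; see \S\ref{scope} for why this is no restriction. Since $S^{[n]}$ is holomorphic symplectic, one integrates over the reduced virtual class of $\overline M_{0,N}(S^{[n]},d)$ to define invariants $\langle\lambda_1,\dots,\lambda_N\rangle_d$. The reduced quantum product is defined over $\C[\hbar]/\hbar^2$ by
\[
\int(\lambda_1\ast\lambda_2)\lambda_3=\int\lambda_1\lambda_2\lambda_3+\hbar\sum_{d\neq0}\langle\lambda_1,\lambda_2,\lambda_3\rangle_d\,s^d .
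\]

Oberdieck \cite{Ob18} conjectured that the two-point invariants, written in terms of the Nakajima operators $\fq_a(\gamma)$, obey a Wick formula built from universal series. These series were made explicit by van Ittersum, Oberdieck and Pixton \cite{IOP}. To state the formula, put $p=e^z$ and
\[
\Theta(z)=(p^{1/2}-p^{-1/2})\prod_{k\geq1}\frac{(1-pq^k)(1-p^{-1}q^k)}{(1-q^k)^2},\qquad \Delta=q\prod_{k\geq1}(1-q^k)^{24},
\]
\[
P=-\partial_z^2\log\Theta,\qquad G=\Theta^2P,\qquad U(x)=\Theta(x+z)/\Theta(x).
\]
For a nonzero integer $a$ let $R_a[f]$ be the residue of $U(x)^af(x)$, taken at $x=0$ if $a>0$ and at $x=-z$ if $a<0$. Set
\[
\varphi_a=R_a[1],\qquad \varphi_{a,b}=R_aR_b[P(x-x')],
\]
where $R_b$ acts in the variable $x'$. We match these residues with the series of \cite{IOP} in Proposition \ref{ode}. Let $a_1,\dots,a_r>0>a_{r+1},\dots,a_N$, let $\gamma_i\in H^{2|\gamma_i|}(S)$, and suppose that
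\begin{equation}\label{lambdas}
\lambda=\prod_{i\leq r}\fq_{a_i}(\gamma_i)1,\qquad \lambda'=\prod_{i>r}\fq_{-a_i}(\gamma_i)1
\end{equation}
lie in $H^*(S^{[n]})$. Summing over all sets $M$ of disjoint pairs in $\{1,\dots,N\}$, define
\[
W_\beta(\lambda,\lambda')=(-1)^{n+r}\prod_{i}a_i^{1-|\gamma_i|}\sum_M\prod_{\{i,j\}\in M}\Big((-1)^{|\gamma_i|}\varphi_{a_i,a_j}\int_S\gamma_i\gamma_j\Big)\prod_{k\text{ unpaired}}\Big(\varphi_{a_k}\int_\beta\gamma_k\Big),
\]
and, expanding in the region $|q|<|p|<1$,
\begin{equation}\label{Ndef}
N_{\beta,m}(\lambda,\lambda')=\big[p^mq^{\beta^2/2}\big]\;\frac{G^n\int\lambda\lambda'-W_\beta(\lambda,\lambda')}{\Theta^2\Delta}.
\end{equation}

\begin{conjecture}[Oberdieck \cite{Ob18}, with the series of \cite{IOP}]\label{conj}
If $\beta$ is primitive, then $\langle\lambda,\lambda'\rangle_{\beta+mA}=(-1)^mN_{\beta,m}(\lambda,\lambda')$.
\end{conjecture}

The case $n=2$, and a few choices of insertions for general $n$, are proved in \cite{Ob18}. In \cite{Ob24b} the generating series of two- and three-point invariants are shown to be quasi-Jacobi forms satisfying a holomorphic anomaly equation, and in \cite{Ob24a} imprimitive classes are reduced to primitive ones. To our knowledge the conjecture has remained open for $n\geq3$.

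\begin{thmx}\label{thmA}
Conjecture \ref{conj} is true. More generally, for every $\beta$,
\[
\langle\lambda,\lambda'\rangle_{\beta+mA}=(-1)^m\sum_{k\mid(\beta,m)}\frac1k\,N_{\beta/k,m/k}(\lambda,\lambda').
\]
\end{thmx}

We deduce Theorem \ref{thmA} from the analogue of \eqref{MOformula}. Let $\Lambda$ be the topological K-group of $S$ with the Euler form $(u,v)=\chi(u,v)$. Put
\[
o=[\cO_S],\qquad \rho=-[\cO_x],\qquad v_n=o+n\rho,
\]
so that $v_n$ is the class of an ideal sheaf of $n$ points. The first Chern class identifies $\langle o,\rho\rangle^\perp$ with $H^2(S,\Z)$, and $\beta+mA\mapsto m\rho-\beta$ identifies $H_2(S^{[n]},\Z)$ with $\Lambda/\Z v_n$.

Adding two free bosons to the lattice vertex algebra of $\Lambda$ gives central charge $26$. The physical states then form a $\Lambda$-graded Lie algebra $\fm$ with an invariant form, by the construction that produces the fake monster Lie algebra \cite{Bor86,Bor90}. Harvey and Moore \cite{HM} proposed that the algebra of BPS states of a K3 surface is of this kind, and $\fm$ will take the place of $\mathfrak g_Q$. The root space $\fm_{v_n}$ is identified with $H^*(S^{[n]})$ by matching two Heisenberg actions (Proposition \ref{fock}). For $\alpha\in\Lambda$ and dual bases $E_i\in\fm_\alpha$, $F_i\in\fm_{-\alpha}$, the Casimir operator
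\[
C_\alpha=\sum_i\ad E_i\,\ad F_i
\]
therefore acts on $H^*(S^{[n]})$, and it preserves degrees. Subtract from $C_\alpha$ the scalar by which it acts on the class of a point. The result $\overline C_d$ depends only on the image $d$ of $\alpha$ in $\Lambda/\Z v_n$ (Lemma \ref{castrace}).

\begin{thmx}\label{thmB}
For $d=\beta+mA$ and all $\lambda,\lambda'\in H^*(S^{[n]})$,
\[
\langle\lambda,\lambda'\rangle_d=-(-1)^m\sum_{k\mid d}\frac1k\int\overline C_{d/k}(\lambda)\,\lambda'.
\]
Equivalently, after the substitution $s^d\mapsto(-1)^ms^d$, these classes contribute
\[
-\hbar\sum_d(D\cdot d)\,\frac{s^d}{1-s^d}\,\overline C_d
\]
to the operator of quantum multiplication by a divisor $D$.
\end{thmx}

For the Hilbert scheme of the plane, divisors generate the localised equivariant quantum cohomology ring \cite{OkP}. A first order deformation of $H^*(S^{[n]})$ is not generated by divisors once $n\geq3$, so Theorem \ref{thmB} does not describe the whole ring. Our final theorem does.

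For a K-theory class $\cE$ on $S\times B$ and $\xi\in\Lambda_\C$ put $\xi_k(\cE)=k!\ch_k\RHom(\xi,\cE)\in H^{2k}(B)$. A \emph{descendent} $\tau$ is a polynomial in the symbols $\xi_k$, $k\geq1$. It is \emph{invariant} if it is formally unchanged when a family of class $v_n$ is twisted by a line bundle from $B$. If $\cI$ is the universal ideal sheaf, every class on $S^{[n]}$ equals $\tau(\cI)$ for an invariant $\tau$ (\S\ref{descendents}).

Given $d=\beta+mA$, put $h=n+m+\beta^2/2$. Let $\cJ$ be the universal ideal sheaf on $S\times S^{[h]}$ twisted by $\cO_S(-\beta)$. With $\Eu_y(C)=\sum_iy^{\rk C-i}c_i(C)$ and formal variables $y_1,y_2$, set $\cI_y=\cI+(e^{y_2}-e^{y_1})\cJ$ and
\begin{equation}\label{oint}
\oint_df=\big[y_1^{-1}y_2^{-1}\big]\int_{S^{[n]}\times S^{[h]}}f\cdot\frac{\Eu_{y_2}(\RHom(\cI,\cJ))}{\Eu_{y_1}(\RHom(\cI,\cJ))}\cdot\frac{\Eu_{y_2-y_1}(T_{S^{[h]}})}{(y_2-y_1)^2}.
\end{equation}
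Here we expand in $|y_1|<|y_2|$, and the expression is zero if $h<0$.

\begin{thmx}\label{thmC}
For $d=\beta+mA$, invariant descendents $\tau_1,\tau_2$ and $\lambda\in H^*(S^{[n]})$,
\[
\langle\tau_1(\cI),\tau_2(\cI),\lambda\rangle_d=-(-1)^m\sum_{k\mid d}\oint_{d/k}\lambda\cdot\frac{\big(\tau_1(\cI_y)-\tau_1(\cI)\big)\big(\tau_2(\cI_y)-\tau_2(\cI)\big)}{y_2-y_1}.
\]
\end{thmx}

The right hand side involves only classical tautological integrals, and Proposition \ref{nakajima} evaluates these as explicit matrix elements in a Fock space.

\subsection{The structure of the proofs of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}}
We prove Theorem \ref{thmC} first. Nesterov's wall-crossing \cite{Nes} and the degeneration formula reduce it to the Donaldson--Thomas theory of $S\times\PP^1$ relative to one fibre. Oberdieck \cite{Ob24a} showed that this theory localises to nested Hilbert schemes, whose virtual classes were described by Gholampour and Thomas \cite{GhT}. That reduction is used in \cite{Ob24a,OP} to prove universality statements and multiple cover formulas. We claim no novelty for it, and in \S\ref{DT} we only bring its output into the form \eqref{oint}.

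The new work is the evaluation of \eqref{oint}, in three steps.
\begin{itemize}
\item Step 1: We read the integral over $S^{[h]}$ as an integral over the diagonal of $S^{[h]}\times S^{[h]}$. The integrand is then the kernel of a product of two of Joyce's vertex operators \cite{Joy}, in the lattice vertex algebra of central charge $24$.
\item Step 2: We lift this product to $\fm$, by comparing Nakajima operators with the operators of Del Giudice, Di Vecchia and Fubini \cite{DDF}. The diagonal becomes the Casimir tensor, which gives Theorem \ref{thmB}.
\item Step 3: Invariance of the form turns a matrix element of $C_\alpha$ into a trace over a root space. The no-ghost theorem turns this into a trace over $26$ free bosons, and Wick's theorem gives Theorem \ref{thmA}.
\end{itemize}
The expectation that Nakajima operators are string oscillators goes back to \cite{HM}; see \cite{DeH} for related actions of Lorentzian Kac--Moody algebras. We use no comparison between $\fm$ and a cohomological Hall algebra.

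\subsection{Other hyperk\"ahler varieties}\label{scope}
Reduced invariants are constant in families in which the curve class stays algebraic. Every pair consisting of a variety of $K3^{[n]}$-type and an effective curve class can be deformed to a pair $(S^{[n]},\beta+mA)$ with $\beta$ effective and nonzero, see \cite{Ob22}. This applies in particular to the multiples of $A$ on $S^{[n]}$. Up to parallel transport, our theorems therefore give the reduced small quantum cohomology of every variety of $K3^{[n]}$-type. We do not treat higher genus, or more than three markings.

\subsection{Conventions}
Cohomology has complex coefficients, and we identify homology and cohomology of smooth projective varieties. The point class of $S$ is $\pt$. We have $(o,o)=2$, $(o,\rho)=-1$, $(\rho,\rho)=0$, and $(\gamma,\gamma')=-\gamma\cdot\gamma'$ on $H^2(S)$.

For families on $S\times B$, the symbol $\RHom$ includes pushforward to $B$. Serre duality gives $\RHom(\cE,\cF)^\vee=\RHom(\cF,\cE)$ in K-theory. We write $e^y\cE$ for the twist of $\cE$ by a formal line bundle with first Chern class $y$.

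Nakajima operators \cite{Nak,Groj} are normalised as in \cite{Leh}. Thus $\fq_a(\gamma)$ adds $a$ points, its adjoint is $(-1)^a\fq_{-a}(\gamma)$, and $[\fq_a(\gamma),\fq_b(\gamma')]=a\,\delta_{a+b,0}\int_S\gamma\gamma'$.

\section{The Lie algebra of physical states}

\subsection{Lattice vertex algebras}
Fix a bimultiplicative $\epsilon\colon\Lambda\times\Lambda\to\{\pm1\}$ with $\epsilon(v,v)=(-1)^{(v,v)/2}$ and $\epsilon(\rho,o)=1$. Let $V=\bigoplus_{v\in\Lambda}V_v$ be the lattice vertex algebra. The space $V_v$ is the Fock module generated by $\ket v$ under modes $\xi_k$, for $\xi\in\Lambda_\C$, with $[\xi_k,\eta_l]=k\delta_{k+l,0}(\xi,\eta)$ and $\xi_0=(\xi,v)$. We write $Y(a,y)=\sum a_{(k)}y^{-k-1}$, so that
\[
Y(\ket u,y)\ket v=\epsilon(u,v)\,y^{(u,v)}\big(\ket{u+v}+O(y)\big).
\]
The Virasoro operators $L^V_k$ have central charge $24$, and $T$ denotes the translation operator.

Let $\se,\sff$ be two further isotropic vectors, orthogonal to $\Lambda$, with $(\se,\sff)=1$. Put
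\[
\tV=V\otimes\C[\se_{-k},\sff_{-k}:k\geq1].
\]
Its Virasoro operators $L_k$ have central charge $26$.

An isometry $g$ of $\Lambda$ acts linearly on $\tV$, by $\ket v\mapsto\ket{gv}$ and $\xi_k\mapsto(g\xi)_k$, fixing $\se$ and $\sff$. It commutes with the Virasoro operators. It respects the products $\tV_u\otimes\tV_v\to\tV_{u+v}$ up to the sign $\epsilon(u,v)\epsilon(gu,gv)$, which is trivial if $u=-v$ or $g=-1$. We write $\theta$ for the automorphism given by $g=-1$.

\subsection{Physical states}
A \emph{physical state} is a primary vector of weight one. If $a$ is physical then $a_{(0)}$ commutes with all $L_k$. Let $\fm=\bigoplus_v\fm_v$ be the space of physical states of $\tV$, modulo those lying in $L_{<0}\tV=\sum_{k>0}L_{-k}\tV$. It is a Lie algebra under $[a,b]=a_{(0)}b$. The formula $a_{(1)}b=(a|b)\ket0$, for $a\in\fm_v$ and $b\in\fm_{-v}$, defines a nondegenerate invariant symmetric form on it \cite{Bor86,Bor90}.

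We use the no-ghost theorem in the following form.

\begin{theorem}[\cite{GoT,FGZ}]\label{noghost}
Let $v\neq0$, and let $\Phi$ be an endomorphism of $\tV_v$ commuting with all $L_k$. Then
\[
\tr_{\fm_v}\Phi=[q^1]\prod_{k\geq1}(1-q^k)^2\,\tr_{\tV_v}\big(\Phi\,q^{L_0}\big).
\]
In particular $\dim\fm_v=[q^{-(v,v)/2}]\,\Delta^{-1}$.
\end{theorem}
\begin{proof}
Over $\C$, the Virasoro module $\tV_v$ is the Fock module of $26$ bosons with a nonzero momentum. By \cite{FGZ} its relative semi-infinite cohomology vanishes outside degree zero, where it is naturally isomorphic to $\fm_v$. The relative complex is the weight one part of the tensor product of $\tV_v$ with an exterior algebra on two generators of each positive weight. The endomorphism $\Phi$ acts on this finite-dimensional complex, and the right hand side is its supertrace.
\end{proof}

\begin{lemma}\label{castrace}
For $X\in\fm_v$ and $X'\in\fm_{-v}$ we have
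\[
(C_\alpha X|X')=\tr_{\fm_{-\alpha}}(\ad X'\,\ad X)=\tr_{\fm_{v-\alpha}}(\ad X\,\ad X').
\]
The operator $C_\alpha-C_{\alpha-v}$ acts on $\fm_v$ as a scalar.
\end{lemma}
\begin{proof}
Invariance gives $([E_i,[F_i,X]]\,|X')=(E_i|\,[X',[X,F_i]])$, which is the first equality. The second is cyclicity of the trace. It follows that $((C_\alpha-C_{\alpha-v})X|X')$ is the trace of $\ad[X,X']$ on $\fm_{v-\alpha}$. Since $[X,X']=(X|X')\,v_{-1}\ket0$, this is a fixed multiple of $(X|X')$.
\end{proof}

\subsection{The Fock space}
For $a\neq0$ define a linear map $\gamma\mapsto\gamma^{(a)}$ on $H^*(S)$ by
\[
1^{(a)}=a\,\sff,\qquad \gamma^{(a)}=-\gamma\ \text{ for }\gamma\in H^2(S),\qquad \pt^{(a)}=a^{-1}\se .
\]
These vectors are orthogonal to $o$ and $\rho$, and
\begin{equation}\label{pairings}
(\gamma^{(a)},\gamma'^{(b)})=a^{1-|\gamma|}b^{1-|\gamma'|}(-1)^{|\gamma|}\int_S\gamma\gamma',\qquad (\gamma^{(a)},\beta)=\int_\beta\gamma .
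\end{equation}
The states $\bq_a(\gamma)=\gamma^{(a)}_{-1}\ket{a\rho}$ are physical, and $\theta\bq_a(\gamma)=-\bq_{-a}(\gamma)$.

\begin{proposition}\label{fock}
For every $n\geq0$ the map
\[
\phi\colon H^*(S^{[n]})\to\fm_{v_n},\qquad \prod_i\fq_{a_i}(\gamma_i)1\mapsto\prod_i\ad\bq_{a_i}(\gamma_i)\,\ket o
\]
is an isomorphism, and $(\phi\lambda\,|\,\theta\phi\lambda')=(-1)^{n+1}\int\lambda\lambda'$. Under $\phi$, each $C_\alpha$ preserves the cohomological degree.
\end{proposition}
\begin{proof}
We have $\bq_a(\gamma)_{(0)}\bq_b(\gamma')=a\,(\gamma^{(a)},\gamma'^{(b)})\,\rho_{-1}\ket{(a+b)\rho}$. This lies in $T\tV$ unless $a+b=0$, and $\rho_{-1}\ket0$ acts on $\fm_{v_n}$ by $-1$. By \eqref{pairings}, the operators $\ad\bq_a(\gamma)$ on $\bigoplus_n\fm_{v_n}$ satisfy the same relations as the $\fq_a(\gamma)$. For $a<0$ they kill $\ket o$, since $\fm_{v_a}=0$. Hence $\phi$ is a nonzero map out of an irreducible Heisenberg module. It is bijective by Theorem \ref{noghost}, because $\dim H^*(S^{[n]})=[q^{n-1}]\Delta^{-1}$.

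The adjoint of $\ad\bq_a(\gamma)$ for the form $(\cdot\,|\theta\,\cdot)$ is $\ad\bq_{-a}(\gamma)$, and the value of the form on $\ket o$ is $\epsilon(o,-o)=-1$. Comparing with the adjoint of $\fq_a(\gamma)$ gives the second claim. Finally, the automorphism $\se\mapsto c\,\se$, $\sff\mapsto c^{-1}\sff$ of $\fm$ preserves the form, so it commutes with $C_\alpha$. It acts on $\phi(H^{2j}(S^{[n]}))$ by $c^{j-n}$.
\end{proof}

\subsection{The light-cone projection}
Geometry will produce operators on $V$ rather than on $\tV$. We relate the two by a variant of the argument of Goddard and Thorn \cite{GoT}.

Let $\Vloc$ be obtained from $\tV$ by inverting $\se_{-1}$. It is again a conformal vertex algebra: its second tensor factor is the subalgebra generated by $\gamma^{\pm1}$ and $\partial\beta$ in the $\beta\gamma$-system on $\C^*$ \cite{MSV}. Consider the vertex subalgebra
\[
V^+=V\otimes\C[\se_{-1}^{\pm1},\se_{-2},\se_{-3},\dots].
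\]
Setting $\se_{-1}=1$ and $\se_{-k}=0$ for $k\geq2$ defines a homomorphism of vertex algebras $\mathrm{ev}\colon V^+\to V$.

\begin{lemma}
We have $\Vloc=V^+\oplus\sum_{k\geq2}L_{-k}\Vloc$.
\end{lemma}
\begin{proof}
Filter $\Vloc=V^+[\sff_{-1},\sff_{-2},\dots]$ by degree in the $\sff_{-i}$. For $k\geq1$ the operator $L_{-k-1}$ raises the degree by at most one. On the associated graded it multiplies by $\sum_{i=1}^k\se_{i-k-1}\sff_{-i}$. The coefficient of $\sff_{-k}$ here is the unit $\se_{-1}$, so these elements form a new system of polynomial variables. By the Poincar\'e--Birkhoff--Witt theorem, $\Vloc$ is freely generated by $V^+$ over the Lie algebra spanned by the $L_{-k}$ with $k\geq2$.
\end{proof}

Let $\Pi\colon\Vloc\to V$ be the projection to $V^+$ followed by $\mathrm{ev}$. Both summands in the lemma are preserved by $T=L_{-1}$, so $\Pi(L_{<0}\Vloc)\subset TV$. We obtain a linear map
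\[
\Pi\colon\fm\to V/TV
\]
commuting with isometries of $\Lambda$. The target is a Lie algebra under $a_{(0)}b$. Call an element of $\fm$ \emph{transverse} if it is congruent modulo $L_{<0}\Vloc$ to a physical state lying in $V^+$. Isometries of $\Lambda$ preserve this property.

\begin{proposition}\label{lightcone}
The transverse elements form a Lie subalgebra of $\fm$, on which $\Pi$ is a Lie algebra homomorphism. This subalgebra contains $\ket o$ and every $\bq_a(\gamma)$, and hence every $\fm_{v_n}$. For $\gamma\in H^2(S)$ we have
\begin{equation}\label{Piq}
\Pi\bq_a(1)=-a\,L^V_{-2}\ket{a\rho},\qquad \Pi\bq_a(\gamma)=-\gamma_{-1}\ket{a\rho},\qquad \Pi\bq_a(\pt)=a^{-1}\ket{a\rho}.
\end{equation}
\end{proposition}
\begin{proof}
Let $a,b$ be physical and congruent to physical states $a^+,b^+\in V^+$. Zero modes of physical states preserve $L_{<0}\Vloc$, and the zeroth product is skew-symmetric modulo $T$. Hence, modulo $L_{<0}\Vloc$,
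\[
a_{(0)}b\equiv a_{(0)}b^+\equiv-b^+_{(0)}a\equiv-b^+_{(0)}a^+\equiv a^+_{(0)}b^+ .
\]
The last state is physical and lies in $V^+$. Since $\mathrm{ev}$ is a homomorphism, the first claim follows.

Of the listed states, only $\bq_a(1)$ does not lie in $V^+$. The vector $\psi=\se_{-1}^{-1}\ket{a\rho}$ is primary of weight $-1$. As the central charge is $26$, the vector $(L_{-2}+\frac32L_{-1}^2)\psi$ is killed by $L_1$ and $L_2$, so it is physical. It equals $\sff_{-1}\ket{a\rho}+w$, where
\[
w=\se_{-1}^{-1}L^V_{-2}\ket{a\rho}-\se_{-3}\se_{-1}^{-2}\ket{a\rho}+\tfrac32T^2\psi\in V^+.
\]
Thus $w$ is physical and $\sff_{-1}\ket{a\rho}\equiv-w$. Applying $\mathrm{ev}$ gives \eqref{Piq}.
\end{proof}

\section{Sheaves and vertex operators}

\subsection{Descendents}\label{descendents}
Let descendents act on $V$ through the modes $\xi_k$, $k\geq1$. For $b\in V_v$ let $\langle\tau,b\rangle$ be the coefficient of $\ket v$ in $\tau b$. This identifies $V_v$ with the graded dual of the algebra of descendents. A family $\cE$ of class $v$ over a projective base $B$ therefore defines
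\[
\iota_\cE\colon H_*(B)\to V_v,\qquad \langle\tau,\iota_\cE(x)\rangle=\int_x\tau(\cE).
\]
By construction $\iota_\cE(\xi_k(\cE)\cap x)=\xi_k\iota_\cE(x)$. If $g$ is $-1$, or the isometry given by a line bundle on $S$, then $\iota_{g\cE}=g\,\iota_\cE$.

A descendent is invariant exactly when it is killed by the derivation $\xi_k\mapsto k\xi_{k-1}$, where $\xi_0=(\xi,v_n)$. Since $[\xi_k,T]=k\xi_{k-1}$, invariant descendents pair to zero with $TV_{v_n}$.

For the universal ideal sheaf and $\gamma\in H^2(S)$ we have
\[
\gamma_1(\cI)=D(\gamma),\qquad o_1(\cI)=-c_1(\cO^{[n]}),\qquad \rho_1(\cI)=0.
\]
The classes $\xi_k(\cI)$ generate $H^*(S^{[n]})$ by \cite{LQW,Mar}. For any $\tau$, the descendent $\cE\mapsto\tau(e^{\rho_1(\cE)}\cE)$ is invariant and has the same value on $\cI$. So invariant descendents represent all of $H^*(S^{[n]})$.

The next lemma is Joyce's geometric formula for vertex operators \cite{Joy,Gro}. We include the short proof to fix signs.

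\begin{lemma}\label{joyce}
Let $\cF,\cE$ be families of classes $u,v$, and let $x',x$ be homology classes of their bases. Then
\[
\big\langle\tau,\,Y(\iota_\cF(x'),y)\,\iota_\cE(x)\big\rangle=\epsilon(u,v)\int_{x'\times x}\tau(e^y\cF+\cE)\,\Eu_y(\RHom(\cE,\cF)).
\]
\end{lemma}
\begin{proof}
The relation $[\xi_k,Y(a,y)]=\sum_j\binom kjy^{k-j}Y(\xi_ja,y)$ matches the expansion of $\xi_k(e^y\cF)$, so we may assume $\tau=1$. Let $\xi^\nu,\eta^\nu$ be dual bases of $\Lambda_\C$. By Wick's theorem, $\langle1,Y(a,y)b\rangle$ is $\epsilon(u,v)$ times the coefficient of $\ket u\otimes\ket v$ in
\[
y^{(u,v)}\exp\Big(\sum_{i+j>0}\frac{(-1)^{i-1}(i+j-1)!}{i!\,j!\,y^{i+j}}\sum_\nu\xi^\nu_i\otimes\eta^\nu_j\Big)(a\otimes b).
\]
The K\"unneth formula gives $\ch\RHom(\cE,\cF)=\sum_{i,j,\nu}\frac{(-1)^j}{i!j!}\xi^\nu_i(\cF)\eta^\nu_j(\cE)$. So the displayed operator is the expression for $\Eu_y(\RHom(\cE,\cF))$ in terms of the Chern character.
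\end{proof}

The identity depends only on Chern characters. It can therefore be applied again with $e^y\cF+\cE$ in place of $\cE$.

\subsection{Virtual projective bundles}
Let $C=[C^0\to C^1]$ be a complex of vector bundles on a projective base. Let $\PP(C)\subset\PP(C^0)$ be the zero locus of $\cO(-1)\to C^1$, with projection $\pi$ to the base. Its relative virtual tangent bundle is $C(1)-\cO$. If $\zeta=c_1(\cO(1))$ and $f$ is a polynomial, the Segre class formula gives
\begin{align}
\pi_*\big(f(\zeta)\cap[\PP(C)]^{\mathrm{vir}}\big)&=\Res_yf(y)\Eu_y(-C),\label{push1}\\
\pi_*\big(f(-\zeta)\cap[\PP(C)]^{\mathrm{vir}}\big)&=(-1)^{\rk C+1}\Res_yf(y)\Eu_y(-C^\vee).\label{push2}
\end{align}

\subsection{Nakajima operators}
Put $B_k=(L^V_{-2}\ket{k\rho})_{(0)}$, an operator on $V$.

\begin{lemma}\label{ope}
If $(\xi,\rho)=1$, then $[[\xi_1,B_k],B_l]=(k+l)B_{k+l}$.
\end{lemma}
\begin{proof}
In this proof we write $L$ for $L^V$, and $\omega$ for the conformal vector of $V$. The vectors $u=\ket{k\rho}$ and $w=\ket{l\rho}$ are primary of weight zero. They lie in a commutative vertex subalgebra, in which we write $T$ as a prime. Put $b=L_{-2}w$. Then
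\begin{align*}
Y(b,y)u&=y^{-1}(e^{yT}w)\,u'+\textstyle\sum_{i\geq0}y^iL_{-2-i}\big((e^{yT}w)\,u\big),\\
Y(\xi_{-1}w,y)u&=k\,y^{-1}(e^{yT}w)\,u+\textstyle\sum_{i\geq0}y^i\xi_{-1-i}\big((e^{yT}w)\,u\big).
\end{align*}
In particular $B_lu=wu'$. We have $L_1b=3w'$, $L_2b=12w$, $\xi_1b=\xi_{-1}w$ and $\xi_2b=2lw$. Skew-symmetry then gives
\[
B_l\,\omega=Tb+\tfrac12w''',\qquad B_l\,\xi_{-1}\ket0=-lb+T(\xi_{-1}w)-lw''.
\]
Since $B_l$ is a derivation of the $(-1)$st product, these formulas give
\begin{align*}
B_l(L_{-2}u)&=T\big(L_{-2}(wu)+\tfrac12w''u\big),\\
B_l(\xi_{-1}u)&=-l\,L_{-2}(wu)+\tfrac k2w''u+T\big(\xi_{-1}(wu)-l\,w'u\big).
\end{align*}
Now $[\xi_1,B_k]=(\xi_{-1}u)_{(0)}+k(L_{-2}u)_{(1)}$. Using $(Tc)_{(0)}=0$ and $(Tc)_{(1)}=-c_{(0)}$, we find
\[
[[\xi_1,B_k],B_l]=-(B_l\xi_{-1}u)_{(0)}-k(B_lL_{-2}u)_{(1)}=(k+l)\big(L_{-2}(wu)\big)_{(0)}.\qedhere
\]
\end{proof}

\begin{proposition}\label{nakajima}
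For $a>0$ we have $\iota_\cI\circ\fq_a(\gamma)=(\Pi\bq_a(\gamma))_{(0)}\circ\iota_\cI$. Consequently $\iota_\cI=\Pi\circ\phi$ as maps $H^*(S^{[n]})\to V/TV$, for every $n\geq0$.
\end{proposition}
\begin{proof}
First let $a=1$, and let $\cO_\Delta$ be the structure sheaf of the diagonal of $S\times S$. The correspondence defining $\fq_1$ is $\PP(\RHom(\cI,\cO_\Delta))$ over $S\times S^{[n]}$. It is smooth of the expected dimension \cite{Leh}. On it, the ideal sheaf of $n+1$ points has class $\cI-\cO_\Delta(1)$. By \eqref{push1}, Lemma \ref{joyce} and $\epsilon(\rho,v_n)=1$,
\[
\iota_\cI\circ\fq_1(\gamma)=\iota_{-\cO_\Delta}(\gamma)_{(0)}\circ\iota_\cI .
\]
If $\ch\xi=(r,c,s)$, then on the family $-\cO_\Delta$ we have $\xi_0=-r$, $\xi_1=c$ and $\xi_2=-2s\,\pt$. Also $(\xi,\xi')=2rr'+rs'+r's-c\cdot c'$. Pairing with $1$, $\xi_1$, $\xi_1\xi_1'$ and $\xi_2$ shows that $\iota_{-\cO_\Delta}$ sends
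\[
\pt\mapsto\ket\rho,\qquad H^2(S)\ni\gamma\mapsto-\gamma_{-1}\ket\rho,\qquad 1\mapsto-L^V_{-2}\ket\rho-T\big((o+\rho)_{-1}\ket\rho\big).
\]
Modulo $T$ this agrees with \eqref{Piq}, which settles the case $a=1$.

By Lehn's relations \cite{Leh}, for $a>0$ and $\gamma'\in H^2(S)$,
\[
\big[[c_1(\cO^{[n]}),\fq_1(1)],\fq_a(1)\big]=-a\,\fq_{a+1}(1),\qquad [D(\gamma'),\fq_a(\gamma)]=a\,\fq_a(\gamma'\gamma).
\]
The map $\iota_\cI$ intertwines $c_1(\cO^{[n]})$ with $-o_1$, and $D(\gamma')$ with $\gamma'_1$. By the first relation, Lemma \ref{ope} with $\xi=-o$, and induction, it intertwines $\fq_a(1)$ with $-aB_a$. For $\gamma,\gamma'\in H^2(S)$ we have
\[
[\gamma_1,B_a]=(\gamma_{-1}\ket{a\rho})_{(0)},\qquad [\gamma'_1,(\gamma_{-1}\ket{a\rho})_{(0)}]=-(\gamma\cdot\gamma')\ket{a\rho}_{(0)},
\]
so the second relation gives the other two cases of \eqref{Piq}. The last claim follows from Proposition \ref{lightcone}, since $\iota_\cI(1)=\ket o$ for $n=0$.
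\end{proof}

\subsection{The diagonal and the Casimir operator}
We can now evaluate \eqref{oint}. For $d=\beta+mA$, the family $\cJ$ has class
\[
\alpha=v_n+m\rho-\beta,
\]
which is a lift of $d$ to $\Lambda$, and $(\alpha,\alpha)=2-2h$.

\begin{proposition}\label{casimir}
For every invariant descendent $\tau$ and every $\lambda\in H^*(S^{[n]})$,
\[
\oint_d\lambda\cdot\tau(\cI_y)=\int_{S^{[n]}}C_\alpha(\lambda)\,\tau(\cI).
\]
\end{proposition}
\begin{proof}
If $h<0$ then $\fm_\alpha=0$ and both sides vanish. Otherwise write the class of the diagonal of $S^{[h]}$ as $\sum_ix_i\times x^i$. Let $g$ be the isometry given by $\cO_S(-\beta)$, so that $gv_h=\alpha$. By Proposition \ref{fock}, the elements
\[
E_i=g\phi(x_i),\qquad F_i=(-1)^{h+1}g\theta\phi(x^i)
\]
form dual bases of $\fm_{\pm\alpha}$. They are transverse, and by Proposition \ref{nakajima} their projections are $\iota_\cJ(x_i)$ and $(-1)^{h+1}\iota_{-\cJ}(x^i)$. As $\tau$ is invariant, Proposition \ref{lightcone} gives
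\[
\int C_\alpha(\lambda)\,\tau(\cI)=\langle\tau,\Pi C_\alpha\phi\lambda\rangle=(-1)^{h+1}\sum_i\big\langle\tau,\ \iota_\cJ(x_i)_{(0)}\,\iota_{-\cJ}(x^i)_{(0)}\,\iota_\cI(\lambda)\big\rangle .
\]
Apply Lemma \ref{joyce} twice, with variable $y_1$ for the inner operator and $y_2$ for the outer one. The cocycles contribute $\epsilon(-\alpha,v_n)\epsilon(\alpha,v_n-\alpha)=\epsilon(\alpha,\alpha)=(-1)^{h+1}$. The sum over $i$ identifies the two copies of $S^{[h]}$. We are left with the coefficient of $y_1^{-1}y_2^{-1}$ in
\[
\int_{S^{[n]}\times S^{[h]}}\lambda\cdot\tau(\cI_y)\,\Eu_{y_2}\big(\RHom(\cI-e^{y_1}\cJ,\cJ)\big)\,\Eu_{y_1}\big(\RHom(\cI,-\cJ)\big),
\]
expanded in $|y_1|<|y_2|$. This is \eqref{oint}, because $-\RHom(\cJ,\cJ)=T_{S^{[h]}}-2\cO$.
\end{proof}

\section{Donaldson--Thomas theory of \texorpdfstring{$S\times\PP^1$}{S x P1}}\label{DT}

\subsection{Wall-crossing and degeneration}
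Consider the Hilbert schemes of curves in $S\times\PP^1$ relative to some fibres over $\PP^1$ \cite{LW}. A curve has \emph{degree} $\beta+mA$ if its class is $\beta+n[\PP^1]$ and its holomorphic Euler characteristic is $n+m$. Each relative fibre gives an evaluation map to $S^{[n]}$. In degree zero the moduli space is $S^{[n]}$, with its fundamental class. In every nonzero degree the obstruction sheaf has a surjective cosection, so the virtual class vanishes and there is a reduced class, of dimension $2n+1$ \cite{MPT,Nes}.

Let $\langle\,|\lambda_1,\lambda_2,\lambda_3\rangle_d$ be the reduced invariant relative to three fibres. Let $\langle\tau|\lambda\rangle_d$ be the reduced invariant of the \emph{cap}. This is relative to the fibre over $\infty$, with insertion $\lambda$ there and insertion $\tau(\mathbb I_0)$, where $\mathbb I_0$ is the derived restriction of the universal ideal sheaf to $S\times\{0\}$. For dimension reasons, $\langle1|\lambda\rangle_d=0$.

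\begin{theorem}[Nesterov \cite{Nes}]\label{nesterov}
We have $\langle\,|\lambda_1,\lambda_2,\lambda_3\rangle_d=\langle\lambda_1,\lambda_2,\lambda_3\rangle_d$.
\end{theorem}

In general Nesterov's wall-crossing formula has a correction term. Here it is a multiple of a degree zero four-point invariant with an insertion of the unit, so it vanishes.

\begin{proposition}\label{degen}
For any descendents $\tau_1,\tau_2$,
\[
\langle\tau_1\tau_2|\lambda\rangle_d=\langle\,|\tau_1(\cI),\tau_2(\cI),\lambda\rangle_d+\langle\tau_1|\tau_2(\cI)\lambda\rangle_d+\langle\tau_2|\tau_1(\cI)\lambda\rangle_d .
\]
\end{proposition}
\begin{proof}
Place $\tau_1$ and $\tau_2$ over distinct points of $\PP^1$, and degenerate $\PP^1$ so that each of these points lies on its own rational tail. We apply the degeneration formula for reduced classes \cite{LW,MPT,Ob24a}. In that formula one component carries the whole degree $d$ and the reduced class, while the others have degree zero and contribute classical cup products. The three components give the three terms.
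\end{proof}

\subsection{Localisation on the cap}
Let $\C^*$ act on $\PP^1$ with tangent character $e^t$ at $0$. We recall Oberdieck's analysis of the reduced localisation formula for the cap \cite{Ob24a}. There are three kinds of fixed components.
\begin{enumerate}
\item The target is expanded at $\infty$, and the rigid part has nonzero degree. These components carry a second cosection and contribute zero.
\item The target is expanded, and the rigid part has degree zero. These contribute rubber integrals against $1/(-t-\psi)$, which involve only negative powers of $t$.
\item The target is not expanded. These contribute the reduced class of the fixed obstruction theory, divided by the Euler class of the moving part.
\end{enumerate}
The equivariant integral is a polynomial in $t$ with constant term $\langle\tau|\lambda\rangle_d$. So this invariant is the coefficient of $t^0$ in the contribution of the third kind.

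\begin{proposition}\label{cap}
For $d=\beta+mA$ and every invariant descendent $\tau$,
\[
\langle\tau|\lambda\rangle_d=-(-1)^m\sum_{k\mid d}\oint_{d/k}\frac{\lambda\cdot\tau(\cI_y)}{y_2-y_1}.
\]
\end{proposition}
\begin{proof}
A fixed point of the third kind is a graded ideal on $S\times\mathbf A^1$. It is given by a chain of ideal sheaves $I_0\subsetneq\dots\subsetneq I_r$ with $I_r\in S^{[n]}$, together with the degrees $0=k_0<\dots<k_r$ in which they first appear. Put $Q_0=I_0$ and $Q_j=I_j/I_{j-1}$. Then $\mathbb I_0=\sum_je^{-k_jt}Q_j$. By localisation on $\PP^1$, the unreduced virtual tangent bundle is
\begin{equation}\label{tvir}
T_{S^{[n]}}+\frac{\RHom(I_r,I_r)-\RHom(\mathbb I_0,\mathbb I_0)}{1-e^{-t}} .
\end{equation}
Its fixed part is
\[
T_{S^{[n]}}+\sum_{j=1}^r\RHom(I_{j-1},Q_j)=T_{S^{[n]}}+\sum_{j=1}^r\big(\RHom(I_{j-1},I_j)-\RHom(I_{j-1},I_{j-1})\big).
\]

Each $I_j$ is a twist of an ideal sheaf of points, and $\mathrm{Ext}^2(I_{j-1},I_j)=0$ for all twisted ideal sheaves of these classes. As in \cite{GhT}, the fixed locus of a given numerical type is therefore an $r$-fold tower of virtual projective bundles $\PP(\RHom(I_{j-1},I_j))$ over a product of Hilbert schemes of points. The fixed part above is the virtual tangent bundle $T'$ of this tower, minus $\cO^{\oplus r}$.

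By Siebert's formula \cite{Sie}, a virtual or reduced class is the component of the appropriate dimension of $c(T')^{-1}\cap c_F$, where $c_F$ is Fulton's canonical class of the fixed locus. The components of dimension less than $\rk T'$ vanish. The reduced fixed class has dimension $\rk T'-r+1$. It is therefore zero for $r\geq2$, and for $r=1$ it is the virtual class of the tower.

Let $r=1$ and $k=k_1$. Then $k$ divides $d$, and $Q_1$ has first Chern class $\beta/k$ and Euler characteristic $m/k$. The fixed locus is $\PP(\RHom(\cJ,\cI))$, with $\cJ$ formed for the class $d/k$. On it $I_0=e^{y_1}\cJ$, where $y_1=c_1(\cO(-1))$. Put $N=-\RHom(Q_1,I_0)$, whose rank is congruent to $m/k$ modulo $2$. The moving part of \eqref{tvir} is
\[
\sum_{j=1}^ke^{jt}N-\sum_{j=1}^{k-1}e^{-jt}N^\vee,
\]
and its inverse Euler class is $(-1)^{m-m/k}\Eu_{kt}(-N)$. Set $y_2=y_1+kt$. Then
\[
\Eu_{kt}(-N)=\Eu_{y_2}(\RHom(\cI,\cJ))\,\frac{\Eu_{y_2-y_1}(T_{S^{[h]}})}{(y_2-y_1)^2}.
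\]
Since $\tau$ is invariant, we also have $\tau(\mathbb I_0)=\tau(e^{kt}\mathbb I_0)=\tau(\cI_y)$.

As $y_1$ is nilpotent, the coefficient of $t^0$ is obtained by dividing by $y_2-y_1$, expanding in $y_1/y_2$, and taking the coefficient of $y_2^{-1}$. Finally push forward by \eqref{push2}. The rank of $\RHom(\cJ,\cI)$ is $2-2n-m/k$, so the total sign is $(-1)^{m-m/k}(-1)^{m/k+1}=-(-1)^m$.
\end{proof}

\section{The structure series}

This section is needed only to compare our formula with the form of the conjecture in the literature. Put $D_q=q\,\partial_q$. The residue formula for $\varphi_a$, $a>0$, is from \cite{IOP}, and the substitution $x\mapsto-z-x$ gives $\varphi_{-a}=-\varphi_a$. The two-index series of \cite{IOP} is defined as the solution of \eqref{odeeq} below that vanishes at $q=0$. So it equals $\varphi_{a,b}+|a|\delta_{a+b,0}$, by the following proposition.

\begin{proposition}\label{ode}
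The series $\varphi_{a,b}$ does not depend on the order of the two residues. Its value at $q=0$ is $-|a|\delta_{a+b,0}$, and
\begin{equation}\label{odeeq}
D_q\varphi_{a,b}=ab\,\varphi_a\varphi_b\,\frac{D_q^2\Theta}{\Theta}+(D_q\varphi_a)(D_q\varphi_b).
\end{equation}
\end{proposition}
\begin{proof}
The order can matter only if $a$ and $b$ have the same sign. The difference is then a residue of the exact form $U^b\,dU^a$. At $q=0$ the function $U$ is a M\"obius transform of $e^x$, so $P(x-x')\,dx\,dx'=dU\,dU'/(U-U')^2$. Taking residues at $U=\infty$ and $U=0$ gives the stated value.

Put $\mathsf A=\Theta'/\Theta$ and $\ell=\log U$, and take $z,q$ generic. The function $\ell'=\mathsf A(x+z)-\mathsf A(x)$ is elliptic with two simple poles. It has two zeros $c_\pm$, which we normalise by $c_++c_-=-z$. Then $\ell'$ is proportional to $\Theta(x-c_+)\Theta(x-c_-)/\Theta(x)\Theta(x+z)$. The heat equation says that $D_q\log\Theta-\frac12(\mathsf A'+\mathsf A^2)$ is independent of $x$. Hence
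\[
D_q\ell=w\,\ell',\qquad w(x)=\tfrac12\big(\mathsf A(x-c_+)+\mathsf A(x-c_-)\big).
\]
Integrating by parts gives $D_qR_a[f]=R_a[D_qf-\partial_x(wf)]$. With $u_a^\pm=R_a[P(x-c_\pm)]$, we get $D_q\varphi_a=\frac12(u_a^++u_a^-)$.

The Frobenius--Stickelberger identity says that
\[
\big(\mathsf A(x-x')+\mathsf A(x'-c)-\mathsf A(x-c)\big)^2-P(x-x')-P(x-c)-P(x'-c)
\]
is constant. Applying $\partial_x\partial_{x'}$ and the heat equation gives
\[
D_qP(x-x')-\partial_x\big(\mathsf A(x-c)P(x-x')\big)-\partial_{x'}\big(\mathsf A(x'-c)P(x-x')\big)=P(x-c)P(x'-c).
\]
Averaging over $c=c_\pm$, we obtain
\[
D_q\varphi_{a,b}=\tfrac12(u_a^+u_b^++u_a^-u_b^-)=(D_q\varphi_a)(D_q\varphi_b)+\tfrac14(u_a^+-u_a^-)(u_b^+-u_b^-).
\]
Comparing poles shows that $\mathsf A(x-c_+)-\mathsf A(x-c_-)-\kappa/\ell'$ is constant in $x$, where $\kappa=\ell''(c_+)$. One more integration by parts gives $u_a^+-u_a^-=\kappa a\varphi_a$. This proves \eqref{odeeq} with $\kappa^2/4$ in place of $D_q^2\Theta/\Theta$. Direct evaluation gives $\varphi_1=\Theta$ and $\varphi_{1,1}=\Theta D_q\Theta$, so the case $a=b=1$ shows that these two coefficients agree.
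\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{thmC}}
By Theorem \ref{nesterov}, Proposition \ref{degen} and the vanishing of $\langle1|\,\cdot\,\rangle_d$,
\[
\langle\tau_1(\cI),\tau_2(\cI),\lambda\rangle_d=\langle\tau_1\tau_2|\lambda\rangle_d-\langle\tau_1|\tau_2(\cI)\lambda\rangle_d-\langle\tau_2|\tau_1(\cI)\lambda\rangle_d+\langle1|\tau_1(\cI)\tau_2(\cI)\lambda\rangle_d .
\]
Apply Proposition \ref{cap} to each of the four terms.\qed

\subsection{Proof of Theorem \ref{thmB}}
Write $\lambda'=\tau(\cI)$ with $\tau$ invariant, and choose $\gamma\in H^2(S)$ with $\gamma\cdot\beta\neq0$. The descendent $\gamma_1$ is invariant and represents $D(\gamma)$. For the class $d/k$ we have
\[
\gamma_1(\cI_y)-\gamma_1(\cI)=(y_2-y_1)\,\frac{\gamma\cdot\beta}k .
\]
Theorem \ref{thmC} and the divisor equation therefore give
\[
\langle\lambda,\lambda'\rangle_d=-(-1)^m\sum_{k\mid d}\frac1k\Big(\oint_{d/k}\lambda\cdot\tau(\cI_y)-\oint_{d/k}\lambda\lambda'\Big).
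\]
Let $\alpha$ be the lift of $d/k$ in Proposition \ref{casimir}. By that proposition, the first term in brackets is $\int C_\alpha(\lambda)\lambda'$. Applied with $\tau=1$, it shows that the second is $\int C_\alpha(\lambda\lambda')$. Since $C_\alpha$ preserves degrees, this is $\int\lambda\lambda'$ times the eigenvalue of $C_\alpha$ on the point class. So the bracket equals $\int\overline C_{d/k}(\lambda)\lambda'$. The second statement follows from the divisor equation by summing over $k$.\qed

\subsection{Proof of Theorem \ref{thmA}}
By Theorem \ref{thmB} it suffices to show that $N_{\beta,m}(\lambda,\lambda')=-\int\overline C_d(\lambda)\lambda'$ for every $d=\beta+mA$. Put $\alpha=v_n+m\rho-\beta$ and $\mu=v_n-\alpha=\beta-m\rho$. Then $\mu\neq0$, and
\[
(\mu,\mu)=-\beta^2,\qquad (\mu,o)=m,\qquad (\mu,\rho)=0.
\]
For $\lambda,\lambda'$ as in \eqref{lambdas}, the elements $\phi\lambda$ and $\theta\phi\lambda'$ are represented by the physical states
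\[
X=\prod_{i\leq r}\bq_{a_i}(\gamma_i)_{(0)}\ket o,\qquad X'=(-1)^{N-r}\prod_{i>r}\bq_{a_i}(\gamma_i)_{(0)}\ket{-o}.
\]
By Proposition \ref{fock}, Lemma \ref{castrace} and Theorem \ref{noghost},
\begin{equation}\label{trace}
\int C_\alpha(\lambda)\lambda'=(-1)^{n+1}\,[q^1]\prod_{k\geq1}(1-q^k)^2\,\tr_{\tV_\mu}\big(X_{(0)}X'_{(0)}\,q^{L_0}\big).
\end{equation}

For a physical state $b$ put $\cY(b,w)=e^wY(b,e^w)$, so that $b_{(0)}$ is the constant term in $e^w$. We recall the formula for traces of free boson vertex operators, see \cite{MT}. Insert states of momenta $u_i$ at points $w_i$, where $\sum u_i=0$. The exponential parts contribute
\[
\frac{q^{(\mu,\mu)/2}}{\prod_k(1-q^k)^{26}}\prod_ie^{(u_i,\mu)w_i}\prod_{i<j}\epsilon(u_i,u_j)\,\Theta(w_i-w_j)^{(u_i,u_j)}.
\]
Oscillators $\zeta_{-1}$ with $\zeta$ orthogonal to all the $u_i$ are contracted by Wick's theorem. A pair at $w,w'$ contributes $(\zeta,\zeta')P(w-w')$, and an unpaired oscillator contributes $(\zeta,\mu)$. In our case $\epsilon(\rho,\rho)=\epsilon(\rho,o)=1$ and $\epsilon(o,-o)=-1$, so
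\begin{multline}\label{correlator}
\tr_{\tV_\mu}\Big(\prod_{i=1}^N\cY(\bq_{a_i}(\gamma_i),-x_i)\ \cY(\ket o,0)\,\cY(\ket{-o},z)\,q^{L_0}\Big)\\
=-\frac{q^{-\beta^2/2}\,p^{-m}}{\Theta(z)^2\prod_k(1-q^k)^{26}}\prod_{i=1}^NU(x_i)^{a_i}\sum_M\prod_{\{i,j\}\in M}(\gamma_i^{(a_i)},\gamma_j^{(a_j)})P(x_i-x_j)\prod_{k\text{ unpaired}}(\gamma_k^{(a_k)},\beta).
\end{multline}
Each coefficient of $q$ on the right is a rational function of $p$ and the $e^{x_i}$. By locality, the different orderings of the operators give the different expansions of this function.

For physical $b,b'$ we have $\cY(b_{(0)}b',w')=[b_{(0)},\cY(b',w')]$. Inside the trace, this commutator is the residue of $\cY(b,w)\cY(b',w')$ at $w=w'$. So $\tr(\cY(X,0)\cY(X',z)q^{L_0})$ is obtained from \eqref{correlator} by taking residues at $x_i=0$ for $i\leq r$ and at $x_i=-z$ for $i>r$. These are the residues $R_{a_i}$. Each carries a sign $-1$ because $w_i=-x_i$, and together with the sign in $X'$ this gives $(-1)^r$. By \eqref{pairings},
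\[
\tr_{\tV_\mu}\big(\cY(X,0)\,\cY(X',z)\,q^{L_0}\big)=(-1)^{n+1}\frac{q^{-\beta^2/2}\,p^{-m}\,W_\beta(\lambda,\lambda')}{\Theta^2\prod_k(1-q^k)^{26}},
\]
expanded in $|p|<1$. Its constant term in $p$ is the trace in \eqref{trace}. Therefore
\[
\int C_\alpha(\lambda)\lambda'=\big[p^mq^{\beta^2/2}\big]\,\frac{W_\beta(\lambda,\lambda')}{\Theta^2\Delta}.
\]

It remains to find the eigenvalue of $C_\alpha$ on the point class. Take $\lambda=\fq_1(\pt)^n1$ and $\lambda'=\fq_1(1)^n1/n!$, which is the unit. Since $\varphi_{1,-1}=-G$, we get $W_\beta(\lambda,\lambda')=G^n$. The eigenvalue is thus $[p^mq^{\beta^2/2}]\,G^n/(\Theta^2\Delta)$. Comparing with \eqref{Ndef} gives $N_{\beta,m}(\lambda,\lambda')=-\int\overline C_d(\lambda)\lambda'$.\qed

\begin{example}
Let $F\in H^2(S,\Z)$ satisfy $F^2=0$ and $F\cdot\beta=1$. By Theorem \ref{thmA}, the series $\sum_m\langle\lambda,\lambda'\rangle_{\beta+mA}(-p)^m$ is the coefficient of $q^{\beta^2/2}$ in
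\begin{align*}
&(-\Theta^2)^{n-1}/\Delta&&\text{for }\lambda=\lambda'=\fq_1(F)^n1,\\
&G^{n-1}/\Delta&&\text{for }\lambda=\fq_1(F)\fq_1(\pt)^{n-1}1,\ \lambda'=D(F),\\
&-\tfrac12G^{n-2}(\partial_zG)/\Delta&&\text{for }\lambda=\fq_2(\pt)\fq_1(\pt)^{n-2}1,\ \lambda'=D(F),\\
&-(D_q\Theta)^2/\Delta&&\text{for }n=2,\ \lambda=\lambda'=\fq_1(\pt)\fq_1(1)1.
\end{align*}
These agree with the evaluations obtained in \cite{Ob18} by different methods.
\end{example}

\end{document}
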